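\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{alg}[equation]{Algorithm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\rbar}{\overline{\rho}}
\newcommand{\Snew}{S^{\mathrm{new}}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\disc}{disc}
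\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\title{Computing Hilbert modular forms in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over totally real fields of fixed degree, we compute the Hecke operator $T_\fp$ on Hilbert newforms of even weight and trivial character in deterministic time polynomial in $\log\Nm\fp$, the weight, the level, and the discriminant of the field. No level is excluded.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation}

Birch \cite{Birch} found that neighbors of definite ternary lattices give a fast way to compute Hecke operators. Hein--Tornar\'ia--Voight \cite[Theorem 1.1]{HTV} developed this into an algorithm for Hilbert newforms of even weight and trivial character over a totally real field $F$. For fixed $F$ and level $\fN$, it computes $T_\fp$ on a space of dimension $d$ in $\widetilde O(d^2\Nm\fp)$ bit operations, provided that $[F:\Q]$ is even or $\fN$ is not a square.

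Both limitations come from the method. In odd degree, a form that is a principal series at every finite place transfers to no definite quaternion algebra. The running time is exponential in the length of $\fp$ because all $\Nm\fp+1$ neighbors are visited. We remove both limitations by using the definite forms only at primes of small norm, and reaching the other primes through Galois representations.

\subsection*{Results}

Let $F$ be totally real of degree $n$, with ring of integers $R$, discriminant $\Delta$, and Galois closure $\Ft$. Let $k\in(2\Z_{\geq1})^n$, put $|k|=\sum_v k_v$, and let $\fN\subseteq R$ be a nonzero ideal. As in \cite{HTV}, for a sign vector $\varepsilon\in\prod_{\fq\mid\fN}\{\pm1\}$ we write $\Snew_k(\wh\Gamma_0(\fN))^\varepsilon$ for the space spanned by the newforms with trivial central character and Atkin--Lehner signs $\varepsilon$. This Hecke module has a model over $\Ft$. Fields are given by reduced integral bases, and ideals by Hermite normal forms.

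\begin{theorem}\label{thm:main}
For each $n\geq1$ there is a deterministic algorithm that, given as input
\begin{center}
a totally real field $F$ of degree $n$, an even weight $k$, a level $\fN$,\\
a sign vector $\varepsilon$, and a prime $\fp\nmid\fN$,
\end{center}
computes the matrix of $T_\fp$ on $\Snew_k(\wh\Gamma_0(\fN))^\varepsilon$, in a basis independent of $\fp$, using
\[ \bigl(\Delta\cdot|k|\cdot\Nm\fN\cdot\log\Nm\fp\bigr)^{O_n(1)} \]
bit operations.
\end{theorem}

The Hecke recursions then give $T_{\mathfrak n}$ for every factored $\mathfrak n$ prime to $\fN$.

The proof uses one recent preprint: the zero-free half-plane for Dedekind zeta functions of Cureton--Thorner \cite{CT}, stated below as Theorem \ref{thm:CT}. It serves only to bound the auxiliary primes. Without it, we still prove that the algorithm is correct and runs in time $C(F,k,\fN)(\log\Nm\fp)^{O_n(1)}$.

Most of the work goes into the following result, which does not depend on \cite{CT}. Put $Q=\Delta|k|\Nm\fN$.

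\begin{theorem}\label{thm:galois}
Suppose that $n$ is even. Let $f$ be a cuspidal eigenform of weight $k$, level $\fN$, and trivial character, and let $K$ be generated over $\Ft$ by its eigenvalues. In time $Q^{O_n(1)}$ one can compute a nonzero integer $\Xi$ with the following property. For each prime $\ell\equiv3\pmod4$ not dividing $\Xi$ and each embedding $\lambda\colon K\to\Q_\ell$, one can compute in deterministic time $(Q\ell)^{O_n(1)}$ a finite Galois extension $L\supseteq F$ and a homomorphism $\Gal(L/F)\to\GL_2(\F_\ell)$ that realizes the residual representation $\rbar_{f,\lambda}$.
\end{theorem}

\subsection*{Discussion}

The quaternionic methods surveyed by Demb\'el\'e--Voight \cite{DV} cover all fields and levels, but they too enumerate $\Nm\fp+1$ cosets. Ba\"it--Page \cite{BP} recently computed the cohomology of a Shimura curve in quasi-linear time from a fundamental polygon. Ternary lattices of square half-discriminant over $\Q$ are studied by De Lauri--Fretwell \cite{DF} and Bhattacharyya--De Lauri--Fretwell \cite{BDF}. The trace formula (see \cite{KSW}) involves about $(\Nm\fp)^{1/2}$ class numbers.

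Running times polynomial in $\log\Nm\fp$ go back to Schoof \cite{Schoof} and Pila \cite{Pila}, whose algorithms apply to a fixed form of weight $2$ once an associated abelian variety is given. For $F=\Q$, Couveignes and Edixhoven \cite{EC} treated level $1$, assuming GRH when the weight varies. Bruin \cite{Bruin} and Javanpeykar \cite{Jav} treated general level, probabilistically and under GRH. We follow their plan of computing residual representations by approximation and applying the Chinese remainder theorem. We know of no earlier result of this kind for general Hilbert modular forms.

The new difficulty is that in even degree a form need not occur on any Shimura curve. We use a different quaternion algebra for each $\ell$. The resulting curves have no cusps and are not presented as covers of one fixed curve, so their heights and their Galois structure must be controlled by other means. We control both through CM points.

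Several ingredients are borrowed. Congruences to forms of cuspidal type are standard (see Kisin \cite[\S3.1]{Kisin}). Computing power series on Shimura curves by linear algebra is the method of Voight--Willis \cite{VW} and Klug--Musty--Schiavone--Voight \cite{KMSV}; here we prove the conditioning that it needs. Our height bound combines Bost's slope method \cite{Bost}, a lifting lemma of the type of Dwork--Robba \cite{DR}, and the height formula of Yuan--Zhang \cite{YZ}.

The exponent in Theorem \ref{thm:main} depends on $n$, and we have not made it explicit. For primes of practical size, the algorithm of \cite{HTV} is far better.

\subsection*{Organization}

Section \ref{sec:overview} describes the method in the simplest case. Section \ref{sec:small} treats Hecke operators of small norm, and section \ref{sec:modl} places $\rbar_{f,\lambda}$ in the Jacobian of a Shimura curve. We attach algebraic invariants to torsion points in section \ref{sec:cm} and bound their heights in section \ref{sec:heights}. Theorem \ref{thm:galois} is proved in section \ref{sec:alg}, and Theorem \ref{thm:main} in section \ref{sec:final}.

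\section{Overview in the real quadratic case}\label{sec:overview}

Let $F$ be real quadratic and let $f$ have weight $(2,2)$ and level $1$. Then $f$ occurs on the definite quaternion algebra with no finite ramification, but on no Shimura curve over $F$. Modulo a prime above $\ell$, however, $f$ is congruent to a form that is supercuspidal at a prime $\fl\mid\ell$. That form occurs on a Shimura curve $X$ ramified at $\fl$, whose genus is polynomial in $\ell$. Linear algebra in the cohomology of a Fuchsian group $\Gamma$ produces an $\ell$-torsion line bundle $\cL$ on $X$ whose Galois conjugates span copies of $\rbar_{f,\lambda}$.

At this stage $\cL$ is only a character $\chi\colon\Gamma\to\mu_\ell$. To see the Galois action, we expand the differentials satisfying $\gamma^*\omega=\chi(\gamma)\omega$ in power series at a CM point $x$, and put the coefficients in echelon form. After one rescaling of the variable, the entries are algebraic numbers of polynomial degree and height, so approximations identify them. Applying a field automorphism $\sigma$ gives the expansions for $\sigma\cL$ at $\sigma x$. The character of $\sigma\cL$ is then read off from how these series transform.

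This last step requires knowing $\sigma x$, and automorphisms of $X$ could hide it, leaving the answer ambiguous by a twist. We prevent this by also recording expansions on a cover of $X$ with an asymmetric level structure.

\section{Hecke operators of small norm}\label{sec:small}

In this section we check that the usual quaternionic algorithms run in time polynomial in $Q$ at primes of norm polynomial in $Q$.

All implied constants depend only on $n$, and finitely many of them are built into the algorithms. A quantity is \emph{small} if it is at most $Q^{O(1)}$, and \emph{polynomial time} means a small number of bit operations. The following standard tasks take polynomial time:
\begin{itemize}
\item computing units and ray class groups of small conductor in fields of bounded degree and small discriminant \cite{Lenstra};
\item computing Hilbert symbols and maximal quaternion orders \cite{Voight} (all integers and finite fields involved are small);
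\item factoring polynomials over number fields, and computing splitting fields of small degree \cite{Landau};
\item recognizing an algebraic number of small degree and logarithmic height from an approximation \cite{KLL}.
\end{itemize}

We normalize eigenvalues so that $|a_\fq|\leq2\sqrt{\Nm\fq}$ for cusp forms; this bound, and temperedness at all places, is due to Blasius \cite{Blasius}. Then $(\Nm\fq)^{|k|}a_\fq$ is a totally real algebraic integer. Other normalizations differ from this one by a power of $\Nm\fq$.

Let $B$ be a quaternion division algebra over $F$, ramified at every real place with at most one exception $\tau$. Suppose that $B$ is unramified at all finite places, except possibly at one prime whose norm is a small prime number $\ell\equiv3\pmod4$. Then $E=F(i)$ embeds in $B$, so $B=E\oplus Ej$ with $j^2=b\in F^\times$ and $ji=-ij$. An odd prime that is inert in $E$ occurs in $b$ to odd order exactly when it ramifies in $B$. So $bR$ is the product of $\disc B$, a divisor of $2$, and the norm of a fractional ideal of $E$. By Minkowski's theorem in $E$, we can take $b\in R$ of small norm. We therefore find $B$ in polynomial time by a search over such $b$ modulo squares of units.

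Fix a maximal order $O\supseteq\Z_E+\Z_Ej$. Taking traces shows that
\begin{equation}\label{eq:index}
2bO\subseteq R[i]+R[i]j.
\end{equation}
Let $U(a)\leq\wh O^\times$ consist of the units congruent to $1$ modulo $a$. A group $U\leq\wh O^\times$ has \emph{small level} if it contains $U(a)$ for a small integer $a$. Let $B_+^\times$ be the group of elements of totally positive norm.

If $B$ is split at $\tau$, we regard $F$ as a subfield of $\C$ via $\tau$. The Shimura curve $X_U$ over $F$ has complex points
\[ X_U(\C)=B^\times\backslash(\mathcal H^\pm\times\wh B^\times)/U. \]
Its components are the curves $\Gamma_h\backslash\mathcal H$, where $\Gamma_h$ is the image of $B_+^\times\cap hUh^{-1}$ in $B^\times/F^\times$. Let $z_\pm\in\mathcal H^\pm$ be the fixed points of $E^\times$.

\begin{lemma}\label{lem:geom}
Suppose that $B$ is split at $\tau$, and that $U$ has small level and is contained in $U(3)$ or $U(5)$. Then $\Gamma_h$ is torsion free. The compact surface $\Gamma_h\backslash\mathcal H$ has small area, systole $\gg1$, and diameter $O(\log Q)$.
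\end{lemma}

\begin{proof}
If $\gamma\in B_+^\times\cap hUh^{-1}$ has a fixed point, then $\gamma/\overline\gamma$ is a root of unity congruent to $1$ modulo $3$ or $5$, so $\gamma$ is central. The area is given by Shimizu's formula.

If $\gamma$ has translation length $l>0$, then the algebraic integer $\trd(\gamma)^2/\nrd(\gamma)$ equals $4\cosh^2(l/2)$ at $\tau$ and lies in $[0,4]$ at the other places. Only finitely many algebraic integers of degree at most $n$ have all conjugates in $[0,5]$, so $l\gg1$.

The first positive Laplace eigenvalue is at least $3/16$, by Gelbart--Jacquet \cite{GJ} and the Jacquet--Langlands correspondence. Hence the Cheeger constant is $\gg1$ \cite{Buser}. The area of a metric ball thus grows exponentially until it reaches half of the total, which bounds the diameter.
\end{proof}

Let $W_k$ be the tensor product over $v\colon F\to\Ft$ of the spaces of harmonic polynomials of degree $k_v/2-1$ on the ternary space $B^0\otimes_{F,v}\Ft$. If $B$ is definite, let $H_k(U)$ be the space of algebraic modular forms of weight $W_k$ and level $\wh F^\times U$ \cite[\S\S3--4]{HTV}. Otherwise, let $H_k(U)$ be the part of $H^1(X_U(\C),W_k)$ fixed by $\wh F^\times$. In parallel weight $2$, let $H_\Z(U)$ be the corresponding group with coefficients in $\Z$.

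\begin{lemma}\label{lem:hecke}
For $U$ of small level, one can compute in polynomial time the spaces $H_k(U)$ and $H_\Z(U)$, and the action of $UhU$ for any $h\in\wh O\cap\wh B^\times$ with $\nrd h$ of small norm.
\end{lemma}

\begin{proof}
Call such an $h$ small. By Minkowski's theorem, followed if necessary by multiplication by $j$, each class in $B_+^\times\backslash\wh B^\times/U$ has a small representative.

Given small $h,h'$, we first list the elements $\gamma\in B_+^\times\cap hUh'^{-1}$ modulo the center. In the indefinite case we impose a bound $d(z_+,\gamma z_+)=O(\log Q)$. Such a $\gamma$ lies in the lattice $I=B\cap h\wh Oh'^{-1}$, and $\nrd\gamma$ generates $\nrd I$. Run through the totally positive generators $\nu$ of $\nrd I$ modulo squares of units, and consider the positive definite form
\[ a+cj\longmapsto\sum_{v\mid\infty}\bigl(|a|_v^2+|b|_v|c|_v^2\bigr)/|\nu|_v\qquad(a,c\in E). \]
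On an element $\gamma$ of norm $\nu$ its value is $n$ in the definite case, and $n-1+\cosh d(z_+,\gamma z_+)$ otherwise. On $I\smallsetminus\{0\}$ it is at least $1$, since $\nrd(\gamma)/\nu$ is a nonzero algebraic integer. So we have a small number of vectors to enumerate in a lattice of rank $4n$. A congruence test decides which have a unit multiple in $hUh'^{-1}$.

This decides whether $h$ and $h'$ are equivalent and finds an equivalence; in the indefinite case we use the diameter bound for $U\cap U(3)$. The definite case follows.

In the indefinite case, choose $r=O(\log Q)$ exceeding the diameter by at least $2$, and list
\begin{equation}\label{eq:Sigma}
\Sigma=\{\gamma\in\Gamma_h:d(z_+,\gamma z_+)\leq2r\}.
\end{equation}
By Macbeath's theorem \cite{Macbeath}, $\Gamma_h$ is generated by $\Sigma$, subject to the relations $ss'=s''$ that hold among its elements. If $\gamma\notin\Sigma$, consider the point at distance $r$ from $z_+$ on the segment from $z_+$ to $\gamma z_+$. It lies within $r-2$ of some $sz_+$; then $s\in\Sigma$, and $s^{-1}\gamma$ has displacement smaller than that of $\gamma$ by at least $2$. So elements of displacement $O(\log Q)$ can be written as words of length $O(\log Q)$ in polynomial time. The cohomology and the Hecke action are now given by linear algebra as in Greenberg--Voight \cite{GV}.
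\end{proof}

The next lemma is Brumley's effective multiplicity one theorem \cite{Brumley}. We repeat his argument to record its uniformity in $F$.

\begin{lemma}\label{lem:sep}
Let $\pi\neq\pi'$ be generated by Hilbert newforms with trivial character and small weights and levels, unramified outside a small integer $m$. Then their eigenvalues differ at some prime $\fq\nmid m$ of small norm.
\end{lemma}

\begin{proof}
Omit the Euler factors dividing $m$. The function $L^m(s,\pi\times\pi')$ is entire. By temperedness and the convexity bound it is at most $(Q(1+|s|))^{O(1)}$ on $\Re s=0$. So its coefficient sums, weighted by $\phi(\Nm\mathfrak a/y)$ for a fixed smooth $\phi\geq0$ supported in $[1,2]$, are small for all $y$.

The coefficients of $L^m(s,\pi\times\pi)$ are nonnegative, and they are at least $1$ at squares of ideals prime to $m$. Using the ideals $a^2R$ with $a\in1+m\Z$, its weighted sums are $\gg y^{1/2n}/m-O(1)$. The two sums coincide if the eigenvalues agree up to norm $2y$, so in that case $y$ is small.
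\end{proof}

\begin{cor}\label{cor:newforms}
The newforms in $\Snew_k(\wh\Gamma_0(\fN))^\varepsilon$, the fields they generate over $\Ft$, and their eigenvalues at all primes $\fq\nmid\fN$ up to any small bound can be computed in polynomial time.
\end{cor}

\begin{proof}
For $F=\Q$ use modular symbols. Otherwise take $B$ unramified at all finite places, so that $B$ is definite exactly when $n$ is even, and take $U=\wh\Gamma_0(\fN)$. Compute $H_k(U)$ and discard the forms that factor through $\nrd$. By Lemma \ref{lem:sep}, the $T_\fq$ of small norm generate the Hecke algebra, which is semisimple. Some combination of them with small integer coefficients is a generator, and we factor its characteristic polynomial. By the Jacquet--Langlands correspondence, the newforms are the systems of multiplicity $1$ for $n$ even, and of multiplicity $2$ for $n$ odd. The Atkin--Lehner operators are covered by Lemma \ref{lem:hecke}.
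\end{proof}

\section{Reduction modulo $\ell$}\label{sec:modl}

From here through section \ref{sec:alg}, the degree $n$ is even. Let $D$ be the definite algebra over $F$ with no finite ramification, and let $f$ be a cuspidal eigenform on $D$ of weight $k$ and level $\wh\Gamma_0(\fN)$. We allow its coefficient field to be any totally real field $K=\Q(\theta)\supseteq\Ft$, where $\theta$ is integral and has a minimal polynomial of small bit size.

An embedding $\lambda\colon K\to\Q_\ell$ identifies the real places $v$ of $F$ with the primes $\fl_v\mid\ell$, all of degree $1$. By Carayol \cite{Car2} and Taylor \cite{Taylor} there is a semisimple representation
\[ \rbar=\rbar_{f,\lambda}\colon G_F\to\GL_2(\F_\ell) \]
whose conductor away from $\ell$ divides $\fN$, and for which $\Frob_\fq$ has characteristic polynomial $T^2-a_\fq T+\Nm\fq$ modulo $\lambda$ whenever $\fq\nmid\ell\fN$. The next lemma is an effective variant of an argument of Dimitrov \cite[\S3.1]{Dimitrov}.

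\begin{lemma}\label{lem:irred}
One can compute in polynomial time a nonzero multiple $\Xi$ of $(|k|+1)!\Nm(\fN)\disc(\theta)$ such that $\rbar$ is absolutely irreducible whenever $\ell\nmid\Xi$.
\end{lemma}

\begin{proof}
Let $P$ be the minimal polynomial of an integral generator of $\Ft$ with small conjugates, and put $c=P(0)\disc(P)\Nm\fN$. For some bounded $t\geq1$, the integer $P(tcP(0))/P(0)\equiv1\pmod c$ has a prime factor $q$. This prime is small, is prime to $\fN$, and splits completely in $\Ft$. Choose $\fq\mid q$. Let $u$ be the order of the ray class group modulo $\fN\infty$, and write $\fq^u=\alpha R$ with $\alpha\equiv1\pmod\fN$ totally positive. Let $s\in K$ be the sum of the $u$th powers of the roots of $T^2-a_\fq T+q$.

Suppose that $\ell\nmid q\,(|k|+1)!\Nm\fN$ and that a character $\psi$ occurs in $\rbar\otimes\overline\F_\ell$. The $\ell$-adic representation of $f$ is crystalline at each $\fl_v$, with Hodge--Tate weights $k_v/2$ and $1-k_v/2$ \cite{Breuil}. By Fontaine--Laffaille theory, $\psi$ is given on inertia at $\fl_v$ by a power of the cyclotomic character with exponent at most $k_v$ in absolute value. Class field theory now gives
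\[ s\equiv\beta+q^u/\beta\pmod\lambda,\qquad\beta=\prod_vv(\alpha)^{e_v}, \]
for some integers $|e_v|\leq k_v$.

The ideals generated by the $v(\alpha)$ in $\Ft$ are nontrivial and pairwise coprime, so $\beta^2/q^u=\prod_vv(\alpha)^{2e_v-1}\neq1$. As $\beta>0$, we get $\beta+q^u/\beta>2q^{u/2}\geq|s|$. Thus $s-\beta-q^u/\beta$ is nonzero. It is integral away from $q$ and has small bit size. Include in $\Xi$ the prime $q$ and the numerators of the norms of these elements, for all of the small number of tuples $(e_v)$.
\end{proof}

Fix $\ell\equiv3\pmod4$ with $\ell\nmid\Xi$, and fix $\lambda$. Note that $\ell>2n+1\geq5$. Through section \ref{sec:alg}, \emph{small} will mean at most $(Q\ell)^{O(1)}$.

Choose a prime $\fl\mid\ell$ and a real place $\tau$. Let $B$ be ramified exactly at $\fl$ and at the real places other than $\tau$, with $b$ and $O$ as in section \ref{sec:small}. Put
\[ m=60\,\ell\,\Nm(\fN)\,|\!\Nm b|,\qquad U_1=U(m),\qquad X_1=X_{U_1}. \]
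Let $J=H^1(X_{1,\overline F},\mu_\ell)$ be the group of $\ell$-torsion line bundles on $X_{1,\overline F}$. We represent an element of $J$ by a character $\Gamma_h\to\mu_\ell$ for each component.

\begin{prop}\label{prop:class}
One can compute in polynomial time an element $\cL\in J$ that is fixed by $\wh F^\times$ and generates a $G_F$-module isomorphic to $\rbar$ or $\rbar^{\oplus2}$.
\end{prop}

\begin{proof}
Let $U_D\leq\wh\Gamma_0(\fN)$ be the subgroup of elements congruent to $1$ modulo $\ell$. Let $P=H_\Z(U_D)$, the group of $\Z$-valued functions on $D^\times\backslash\wh D^\times/\wh F^\times U_D$. The group $G=\PGL_2(R/\fl)$ acts on this finite set. Its stabilizers are quotients of finite subgroups of $D^\times/F^\times$, so they have order prime to $\ell$ because $\ell>2n+1$. Hence $P\otimes\Z_\ell$ is a projective $\Z_\ell[G]$-module. Let $P^c\subseteq P$ be the saturated sublattice of functions whose sum over the translates by each Sylow $\ell$-subgroup of $G$ vanishes. Then $P^c\otimes\C$ is the part of $P\otimes\C$ on which $G$ acts through cuspidal representations.

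\emph{Step 1: an eigenvector in $P^c/\ell$.} Via $\lambda$, the function $h\mapsto h_\ell^{-1}f(h)$ takes values in $\bigotimes_v\Sym^{k_v-2}(\Q_\ell^2)\otimes\det^{1-k_v/2}$. Scale it to be integral and nonzero modulo $\ell$. Any nonzero coordinate of its reduction is a vector $\varphi\in P/\ell$ with $T_\fq\varphi=a_\fq\varphi$ for all $\fq\nmid m$. It lies in a sum of copies of the irreducible $G$-module $\overline W=\Sym^r\otimes\det^{-r/2}$, where $r=k_v-2\leq\ell-3$ and $\fl=\fl_v$.

Consider the cuspidal representation of $\GL_2(\F_\ell)$ attached to the Teichm\"uller lift of the character $x\mapsto x^{r+2}$ of $\F_{\ell^2}^\times$. By comparison of Brauer characters, its reduction has constituents $\Sym^r\otimes\det$ and $\Sym^{\ell-3-r}\otimes\det^{r+2}$. After twisting and extending scalars, we obtain a lattice $\Theta$ in a cuspidal representation of $G$ with a surjection $\Theta\to\overline W$. Every $G$-map $\Theta\to P/\ell$ lifts to the $\ell$-adic completion of $P$, since the obstruction lies in $H^1(G,\Theta^\vee\otimes P)=0$. The lift lands in the cuspidal part. So every copy of $\overline W$ in $P/\ell$ lies in $P^c/\ell$, and in particular $\varphi\in P^c/\ell$.

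\emph{Step 2: transfer to $X_1$.} Put $H=H_\Z(U_1)$. An automorphic representation contributing to $P^c$ is supercuspidal of depth zero at $\fl$. It therefore transfers to $B^\times$ and contributes to $H$. Let $\TT$ be the $\Q$-algebra generated by all $T_\fq$ with $\fq\nmid m$, acting on $(H\oplus P^c)\otimes\Q$. It is semisimple, and so it acts faithfully on $H\otimes\Q$. By Lemmas \ref{lem:hecke} and \ref{lem:sep} we can compute $\TT$, and then the order $\TT_0\subseteq\TT$ of elements preserving $H\oplus P^c$. This order contains \emph{every} $T_\fq$ with $\fq\nmid m$.

Compute the annihilator $I\subsetneq\TT_0$ of $\varphi$. It contains $\ell$. Since $H$ is a faithful $\TT_0$-module, any maximal ideal containing $I$ lies in the support of $H/\ell$. Hence $I$ kills a nonzero element of $H\otimes\mu_\ell\subseteq J$. Compute one and call it $\cL$. It satisfies $T_\fq\cL=a_\fq\cL$ for all $\fq\nmid m$.

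\emph{Step 3: the Galois action.} The simultaneous eigenspace in $H\otimes\mu_\ell$ for these eigenvalues is stable under $G_F$. On it we have the congruence relation $\Frob_\fq^2-a_\fq\Frob_\fq+\Nm\fq=0$ \cite{Car1}. By Chebotarev's theorem, every $\sigma\in G_F$ is annihilated there by the characteristic polynomial of $\rbar(\sigma)$. As $\rbar$ is absolutely irreducible, the theorem of Boston--Lenstra--Ribet \cite{BLR} shows that the eigenspace is a direct sum of copies of $\rbar$. A cyclic submodule is then a quotient of $\mathrm M_2(\F_\ell)\simeq\rbar^{\oplus2}$.
\end{proof}

\section{Expansions at CM points}\label{sec:cm}

In this section we attach matrices to CM points and torsion line bundles, compatibly with the Galois action. Define the auxiliary level
\[ U=U_1\cap\bigl(\wh R+\wh R\,(i+j)+m^5\wh O\bigr). \]
It is a group containing $U(m^5)$. Put $X=X_U$ and let $\pr\colon X\to X_1$ be the projection.

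Let $\cZ_\pm\subseteq X(\C)$ be the set of points $[z_\pm,h]$ with $h\in\wh E^\times$, and let $\cZ=\cZ_+\cup\cZ_-$. By Shimura's reciprocity law \cite{Shimura}, these points are defined over the ray class field of $E$ of conductor $m^5$, and $G_E$ preserves each of the two halves $\cZ_\pm$. Complex conjugation exchanges the halves \cite{MS}. Since $G_F$ permutes the components of $X$ transitively, $\cZ$ meets every component.

At any point of a compact hyperbolic Riemann surface, uniformization by the unit disc gives a local coordinate $w$, unique up to rotation. We call its nonzero multiples the \emph{linear coordinates} at that point. They are compatible with \'etale covers.

\begin{lemma}\label{lem:linear}
Let $x\in\cZ$. Every automorphism $\sigma$ of $\C$ carries linear coordinates at $x$ to linear coordinates at $\sigma x$.
\end{lemma}

\begin{proof}
We may work at the image $x_0=[z,h]$ of $x$ on $X_{U(a)}$, where $a=3$ or $5$. Let $\alpha=2+i$ and $U'=U(a)\cap\alpha U(a)\alpha^{-1}\supseteq U(5a)$. The projection and right multiplication by $\alpha$ give \'etale maps
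\begin{equation}\label{eq:corr}
\pi_1,\pi_2\colon X_{U'}\to X_{U(a)}
\end{equation}
defined over $F$. We have $\pi_2[z',h]=[\alpha^{-1}z',h]$. So the germ $\phi=\pi_2\pi_1^{-1}$ through the point $[z,h]$ fixes $x_0$ and multiplies $w$ by $\mu=((3+4i)/5)^{\pm1}$.

The germ $\sigma\phi$ also comes from an \'etale correspondence. It is therefore a local isometry, and so acts by a scalar on the linear coordinates at $\sigma x_0$. Since $\mu$ is not a root of unity, a formal coordinate that is an eigenvector for $\sigma\phi$ is unique up to scaling.
\end{proof}

Let $t$ be a linear coordinate at $x\in\cZ$. Let $\Omega(x)\subseteq\C[[t]]\,dt$ be the space of expansions of holomorphic differentials on the component of $X$ containing $x$. For $\cL'\in J$, with character $\chi$ on the component of $X_1$ containing $\pr x$, let $\Omega(x,\cL')$ be the space of expansions of holomorphic differentials on the disc with $\gamma^*\omega=\chi(\gamma)\omega$. This is the $\chi$-eigenspace in the differentials of the cyclic cover defined by $\cL'$, so it is an algebraic object, and it is nonzero by Riemann--Roch. For $\sigma\in G_F$, using the coordinates $t$ and $\sigma t$, we have
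\begin{equation}\label{eq:equiv0}
\sigma\Omega(x)=\Omega(\sigma x),\qquad\sigma\Omega(x,\cL')=\Omega(\sigma x,\sigma\cL').
\end{equation}

The next lemma is the reason for the choice of $U$.

\begin{lemma}\label{lem:rigid}
Let $x,x'$ lie in the same half of $\cZ$. Let $\iota$ be an isomorphism between their components with $\iota(x)=x'$. Then $\pr\circ\iota=c\circ\pr$ for some $c\in\wh F^\times$. If $x=x'$, then $\iota$ is the identity.
\end{lemma}

\begin{proof}
Write $x=[z,h]$ and $x'=[z,h']$. The map $\iota$ lifts to a rotation $r$ about $z$ with $r\Gamma_hr^{-1}=\Gamma_{h'}$. The commensurator of $\Gamma_h$ is $B_+^\times/F^\times$ \cite[\S8.4]{MR}, so we may take $r\in E^\times$. Put $s=h^{-1}r^{-1}h'\in\wh E^\times$. Then $\iota[z',h]=[z',hs]$ and $\Gamma_{hs}=\Gamma_h$. We must show that $s\in\wh F^\times U_1$.

Let $U^1\leq U$ be the subgroup of norm $1$. Each element of $B^\times\cap hU^1h^{-1}$ has a scalar multiple in $hsU(hs)^{-1}$, and comparing norms shows that the scalar is a unit. By strong approximation,
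\[ s^{-1}U^1s\subseteq\wh R^\times U. \]
At a prime $v\nmid m$, the group $U_v^1=\SL_2(R_v)$ spans $O_v$. So $s_v$ normalizes $O_v$, and $s_v\in F_v^\times O_v^\times$.

Let $v\mid m$, and drop the subscript on $s$. Put $y=i+j$ and $u=(1+my)(1-my)^{-1}\in U_v^1$. Then $u-\overline u=4my/(1-m^2y^2)$, and the denominator is a unit of $R_v$. Since $s^{-1}us\in R_v+R_vy+m^5O_v$, there is $a\in R_v$ with
\[ 4m\bigl(i+(\overline s/s)j\bigr)=4m\,s^{-1}ys\equiv a(i+j)\pmod{m^5O_v}. \]
By \eqref{eq:index}, both $4m-a$ and $4m\overline s/s-a$ lie in $m^4R_v[i]$. Hence $s/\overline s\in1+(m^3/4)R_v[i]$, and so $s_1=(1+s/\overline s)/2$ lies in $1+mR_v[i]$. As $s_1/\overline{s_1}=s/\overline s$, we get $s\in F_v^\times s_1\subseteq F_v^\times U_{1,v}$. This proves the first claim.

If $x=x'$, take $h'=h$. Then $r$ normalizes a cocompact Fuchsian group, so the rotation has finite order. Also $r\in\wh F^\times U_1$. Thus $r/\overline r$ is a root of unity congruent to $1$ modulo $m$, and it equals $1$.
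\end{proof}

Fix a small integer $M>4g^2$ for all genera $g$ of components of $X$ and of cyclic covers of degree $\ell$ of components of $X_1$. We also take $M\geq M_0$, with $M_0$ as in Lemma \ref{lem:numeric} below. Reduction modulo $t^M$ is injective on all of the spaces above.

\begin{lemma}\label{lem:trunc}
Let $t,t'$ be linear coordinates at $x,x'\in\cZ$. Suppose that $\Omega(x)$ and $\Omega(x')$, written in these coordinates, agree to order $M$. Then there is an isomorphism $\iota$ between the components with $\iota(x)=x'$ and $\iota^*t'=t$.
\end{lemma}

\begin{proof}
The components are not hyperelliptic. Indeed, each covers a component of $X_{U(15)}$, and by strong approximation the latter has a deck transformation of order $5$ over $X_{U(3)}$. This acts freely, whereas an automorphism of odd order of a hyperelliptic curve has a fixed point.

Choose bases $(\omega_\nu)$ and $(\omega'_\nu)$ that agree to order $M$. The canonical image of each curve is cut out, as a set, by forms of degree at most $2g-2$. Such a form vanishing on one curve gives a pluricanonical form on the other with a zero of order at least $M>(2g-2)^2$, so it vanishes there too. The canonical images therefore coincide. This gives $\iota$ with $\iota(x)=x'$ and $\iota^*\omega'_\nu=\kappa\omega_\nu$ for a constant $\kappa$.

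We have $\iota^*t'=\zeta t$ for some $\zeta$. There are differentials vanishing at $x$ to orders exactly $0$ and $1$, and their leading coefficients give $\zeta=\kappa=\zeta^2$. So $\zeta=1$.
\end{proof}

Consider the reduced row echelon matrix of $\Omega(x)$ modulo $t^M$. The \emph{weight} of an entry is its column index minus that of the pivot in its row. Replacing $t$ by $ct$ multiplies an entry of weight $e$ by $c^{-e}$.

The weights of the nonzero entries have greatest common divisor $1$. Otherwise $t$ and $\zeta t$ would give the same matrix for some $\zeta\neq1$, contradicting Lemmas \ref{lem:trunc} and \ref{lem:rigid}. By a fixed rule depending only on the positions of the nonzero entries, choose a monomial in them of total weight $1$, with small integer exponents. There is a unique linear coordinate $t_x$ for which this monomial equals $1$.

Let $A(x)$ and $A(x,\cL')$ be the reduced row echelon matrices of $\Omega(x)$ and $\Omega(x,\cL')$ modulo $t_x^M$. By Lemma \ref{lem:linear} and \eqref{eq:equiv0}, we have $\sigma t_x=t_{\sigma x}$ and
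\begin{equation}\label{eq:equiv}
\sigma A(x)=A(\sigma x),\qquad\sigma A(x,\cL')=A(\sigma x,\sigma\cL')
\end{equation}
for every automorphism $\sigma$ of $\C$ over $F$. Let $L_0$ be the compositum of $F(\mu_\ell)$, the field cut out by $\rbar$, and the ray class field of $E$ of conductor $m^5$. It is Galois over $F$ of small degree, and it contains the entries of all $A(x)$ and $A(x,\cL)$.

\section{Heights}\label{sec:heights}

We now show that these entries have small height. We use the following standard facts about a curve of genus at least $2$ over $\C_p$ \cite[Chapter 4]{Ber1}.

Each rational point lies in a largest open disc, namely its component in the complement of the skeleton of the stable model. If $s$ identifies this disc with the open unit disc, then $ds$ generates the dualizing sheaf of the stable model at the point, and sections of that sheaf lie in $\mathcal O_{\C_p}[[s]]\,ds$. Consequently, on any embedded disc $|s|<\rho$, such a section $\sum b_\nu s^\nu ds$ satisfies $|b_\nu|\leq\rho^{-\nu-1}$.

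\begin{lemma}\label{lem:lift}
A finite \'etale cover of degree at most $N$ of the open unit disc over $\C_p$ has a section through any point above $0$ on the disc $|s|<\rho_p$. Here $\rho_p=1$ if $p>N$, and $\rho_p=p^{-1/(p-1)}/N$ otherwise.
\end{lemma}

\begin{proof}
If $p>N$, the monodromy group has order prime to $p$, and such covers of a disc are split \cite[\S6.3]{Ber2}.

In general, choose $\rho<1$ outside $|\C_p^\times|$. Each point above the Gauss point of radius $\rho$ is of type $3$, so it lies on the skeleton of an annulus with a coordinate $u$. At this point the Laurent series of $s$ has a unique dominant term, whose exponent $e$ satisfies $1\leq\pm e\leq N$. Therefore $|u\,ds/du|\geq|e|_p\,\rho\geq\rho/N$, while $|u\,d\varphi/du|\leq|\varphi|$ for every function $\varphi$.

These points form the Shilov boundary of the affinoid above $|s|\leq\rho$. So $d/ds$ has norm at most $N/\rho$ on that affinoid. Taylor expansion at the given point thus converges for $|s|<\rho\,p^{-1/(p-1)}/N$ and defines a section. Let $\rho\to1$.
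\end{proof}

We also need the arithmetic Hodge bundle on the Shimura curve of level $\wh O^\times$.

\begin{theorem}[{Yuan--Zhang \cite[\S4.2 and Theorem 1.7]{YZ}}]\label{thm:YZ}
The Hodge bundle extends to a hermitian $\Q$-line bundle with the following properties.
\begin{enumerate}
\item[(a)] At each archimedean place its metric is the hyperbolic metric $\|dz\|=2\Im z$.
\item[(b)] For $a=3,5$ and away from $a$, its pullback to $X_{U(a)}$ is the dualizing sheaf of the minimal regular model, which is semistable there.
\item[(c)] The image of each $x\in\cZ$ has height $-L'(0,\eta)/L(0,\eta)+\frac12\log(\ell/d_{E/F})$. Here $\eta$ is the character of $E/F$, and $d_{E/F}$ is the norm of the relative discriminant.
\end{enumerate}
\end{theorem}

The hypotheses for (c) hold because $\Z_E\subseteq O$, the prime $\fl$ is unramified in $E$, and at least two places ramify. The height in (c) is bounded above by a small number: $L(0,\eta)\gg1$ by the class number formula, and $|L'(0,\eta)|$ is small by convexity.

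Fix $x\in\cZ$ and put $t=t_x$. Let $\xi$ be the tangent vector with $dt(\xi)=1$; it is defined over $L_0$. We write $\sum_v$ for the sum over the places of $L_0$ with weights $[L_{0,v}:\Q_v]/[L_0:\Q]$, where $|\cdot|_v$ extends the usual absolute value on $\Q_v$. The Hodge bundle gives dual norms $\|\xi\|_v$, and by Theorem \ref{thm:YZ}(c),
\begin{equation}\label{eq:xi}
\sum_v\log\|\xi\|_v\quad\text{is bounded above by a small number.}
\end{equation}

Let $Y$ be either the component of $X$ through $x$, or the connected cyclic cover defined by $\cL$ of the component of $X_1$ through $\pr x$, pointed above $\pr x$. It is defined over $L_0$. For a regular differential $\omega$ on $Y$, let $\|\omega\|_v$ be the $L^2$ norm if $v$ is archimedean. If $v$ is finite, use the norm whose unit ball consists of the sections of the dualizing sheaf of the stable model.

\begin{lemma}\label{lem:local}
There are $C_v\geq1$, with $\sum_v\log C_v$ small, such that every regular differential $\omega=\sum a_\nu t^\nu dt$ on $Y$ satisfies
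\[ |a_\nu|_v\leq C_v\,\|\omega\|_v\,\|\xi\|_v^{\nu+1}\qquad(0\leq\nu<M). \]
\end{lemma}

\begin{proof}
Let $v$ be archimedean. The conjugate curve $Y_v$ is an \'etale cover of a Shimura curve of level $U(3)$, for the quaternion algebra split at the real place below $v$ \cite[\S4]{YZ}. So its systole is $\gg1$ by Lemma \ref{lem:geom}. By Lemma \ref{lem:linear}, the conjugate of $t$ is a multiple of $w$, and $|dw(\xi)|=\|\xi\|_v$. Cauchy's estimate on an embedded disc gives $C_v=\exp O(M)$.

Let $v\mid p$ be finite, and choose $a\in\{3,5\}$ prime to $p$. Let $s$ be a coordinate on the largest open disc around the image $x_0$ of $x$ in $X_{U(a)}$, with $s(x_0)=0$. By Theorem \ref{thm:YZ}(b), $|ds(\xi)|_v=\|\xi\|_v$. Apply Lemma \ref{lem:lift} with a small $N\geq5$ bounding the degrees of $Y\to X_{U(a)}$ and of the maps \eqref{eq:corr}. Put $\rho_v=\rho_p\min(|\mu|_v,|\mu|_v^{-1})$. Then $\sum_v\log(1/\rho_v)$ is small.

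The disc $|s|<\rho_p$ lifts to an embedded disc in $Y$. So if $\|\omega\|_v\leq1$, the first $M$ coefficients of $\omega$ with respect to $s$ are bounded by $\rho_v^{-M}$.

The same disc lifts along $\pi_1$ and along $\pi_2$. The two lifts are concentric subdiscs of one open disc in $X_{U'}$, and the ratio of their radii is $|\mu|_v$. So the germ $\phi(s)=\mu s+\cdots$ converges on $|s|<\rho_v$ and is bounded there by $1$. The coefficient $\phi_{e,\nu}$ of $s^\nu$ in the power $\phi(s)^e$ therefore satisfies $|\phi_{e,\nu}|_v\leq\rho_v^{-\nu}$.

Write $T=ds(\xi)\,t=\sum_{\nu\geq1}\kappa_\nu s^\nu$, so that $\kappa_1=1$. The equation $T\circ\phi=\mu T$ gives Koenigs's recursion
\[ (\mu-\mu^\nu)\kappa_\nu=\sum_{e<\nu}\kappa_e\phi_{e,\nu}. \]
By induction, for $\nu\leq M$,
\[ |\kappa_\nu|_v\leq\Lambda_v:=\prod_{e=2}^M\rho_v^{-e}\max\bigl(1,|\mu-\mu^e|_v^{-1}\bigr). \]
The number $\mu-\mu^e$ is nonzero of height $O(e)$, so $\sum_v\log\Lambda_v$ is small. To order $M$, the series $\Lambda T$ is an integral series in $\Lambda s$ with linear coefficient $1$, for any scalar $\Lambda$ of absolute value $\Lambda_v$. The same then holds for the inverse series. Substituting, the first $M$ coefficients of $\omega$ with respect to $T$ are bounded by $C_v=(\Lambda_v/\rho_v)^M$. Finally, rescale from $T$ to $t$.
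\end{proof}

\begin{prop}\label{prop:height}
Let $\Omega$ be $\Omega(x)$ or $\Omega(x,\cL)$.
\begin{enumerate}
\item[(a)] Form the matrix of the first $M$ coefficients, with respect to $w$, of an orthonormal basis of $\Omega$. Each nonzero maximal minor $\delta$ has $|\log|\delta||$ small.
\item[(b)] The entries of $A(x)$ and $A(x,\cL)$ have small logarithmic height.
\end{enumerate}
\end{prop}

\begin{proof}
The deck group of $Y$ over its base has order $1$ or $\ell$. It splits the differentials on $Y$ into eigenspaces $\Omega_\psi$, one of which is $\Omega$. At archimedean places these are orthogonal, and we give them the induced norms. At a finite place, give $\Omega_\psi$ the norm whose unit ball is the projection of the unit ball of $\|\cdot\|_v$. Lemma \ref{lem:local} remains true after multiplying $C_v$ by $|\ell|_v^{-1}$ at the finite places.

Let $e_\psi$ be the wedge product of an $L_0$-basis of $\Omega_\psi$, and put $\deg\Omega_\psi=-\sum_v\log\|e_\psi\|_v$. The direct sum of the projected unit balls contains the original ball. So $\sum_\psi\deg\Omega_\psi$ is at least the stable Faltings height of $Y$, and Bost's bound (see \cite[\S2.4]{Jav}) gives
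\begin{equation}\label{eq:bost}
\sum_\psi\deg\Omega_\psi\geq-g(Y)\log2\pi.
\end{equation}

For a set $I\subseteq\{0,\dots,M-1\}$ of size $\dim\Omega_\psi$, let $\delta_I$ be the corresponding minor of the chosen basis in the coordinate $t$. Put $\wt I=\sum_{\nu\in I}(\nu+1)$ and
\[ \|\delta_I\|_v=\frac{|\delta_I|_v}{\|e_\psi\|_v\,\|\xi\|_v^{\wt I}}. \]
By Lemma \ref{lem:local} and expansion of the determinant, $\sum_v\max(0,\log\|\delta_I\|_v)$ is small. If $\delta_I\neq0$, the product formula gives
\begin{equation}\label{eq:product}
\sum_v\log\|\delta_I\|_v=\deg\Omega_\psi-\wt(I)\sum_v\log\|\xi\|_v.
\end{equation}

Some minor is nonzero, so \eqref{eq:xi} and \eqref{eq:product} bound each $\deg\Omega_\psi$ above by a small number. Then \eqref{eq:bost} bounds each $-\deg\Omega_\psi$ above by a small number. Using \eqref{eq:xi} and \eqref{eq:product} once more, we conclude that $\sum_v|\log\|\delta_I\|_v|$ is small for every nonzero minor.

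At the place given by $L_0\subset\C$, the number $\|\delta_I\|_v$ is the absolute value of the minor in (a). Since $[L_0:\Q]$ is small, (a) follows.

For (b), an echelon entry is, up to sign, a ratio $\delta_{I'}/\delta_I$, and its weight is $\wt I'-\wt I$. Divide it by the appropriate power of the monomial of weight $1$ defining $t_x$, whose value is $1$. This writes the entry as a monomial in minors of $\Omega$ and $\Omega(x)$, with small exponents, in which the factors $\|e_\psi\|_v$ and $\|\xi\|_v$ cancel. Its $v$-adic absolute value is thus the same monomial in the $\|\delta_I\|_v$, and its height is small.
\end{proof}

\section{Computing the Galois action}\label{sec:alg}

It remains to pass between characters and power series, in both directions. Let $\Gamma$ uniformize the component of $X$ or $X_1$ at a point of $\cZ$, acting on the unit disc with that point at $w=0$. Let $r$ and $\Sigma$ be as in \eqref{eq:Sigma}, and let $\cB$ be the hyperbolic ball of radius $r$ about $0$. For a character $\chi\colon\Gamma\to\mu_\ell$, let $\Omega_\chi$ be the space of holomorphic differentials on the disc with $\gamma^*\omega=\chi(\gamma)\omega$. Write $\|\cdot\|_\cB$ for the $L^2$ norm on $\cB$.

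\begin{lemma}\label{lem:numeric}
\begin{enumerate}
\item[(a)] Given $\chi$, any small number of Taylor coefficients of a $\|\cdot\|_\cB$-orthonormal basis of $\Omega_\chi$ can be computed to any small number of bits in polynomial time.
\item[(b)] There is a small $M_0$ with the following property. For small $M\geq M_0$, the character $\chi$ can be computed in polynomial time from the first $M$ coefficients of any nonzero $\omega\in\Omega_\chi$, scaled to have maximum modulus $1$ and given to a suitable small number of bits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=\ker\chi\backslash\mathcal H$. The ball $\cB$ covers $\Gamma\backslash\mathcal H$, and a ball of radius $O(r)$ covers it with small multiplicity. So for $\chi$-equivariant forms, the $L^2$ norms on $Y$, on $\cB$, and on any ball about $0$ of radius between $r$ and $3r+1$ agree up to small factors.

The Euclidean radii of the balls of radius $3r$ and $3r+1$ have ratio $1-(Q\ell)^{-O(1)}$, and the forms $w^\nu dw$ are orthogonal on both. So there is a small $C$ such that the truncation $\omega_N$ of $\omega\in\Omega_\chi$ to $N$ terms satisfies
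\begin{equation}\label{eq:tail}
\|\gamma^*(\omega-\omega_N)\|_\cB\leq Ce^{-N/C}\|\omega\|_\cB\qquad(\gamma\in\Sigma).
\end{equation}
Take $M_0$ so that $Ce^{-M_0/C}\leq1/(10\ell)$. Then $\|\gamma^*\omega_M-\zeta\omega_M\|_\cB/\|\omega_M\|_\cB$ is less than $1/\ell$ for $\zeta=\chi(\gamma)$. It exceeds $3/\ell$ for every other $\zeta\in\mu_\ell$, as distinct $\ell$th roots of unity are at least $4/\ell$ apart. These norms can be computed by expanding in power series. This proves (b).

For (a), define for any holomorphic differential $\omega$ on the disc
\[ \Err(\omega)^2=\sum_{\gamma\in\Sigma}\|\gamma^*\omega-\chi(\gamma)\omega\|_\cB^2. \]
We claim that, after enlarging $C$,
\begin{equation}\label{eq:stable}
\operatorname{dist}_\cB(\omega,\Omega_\chi)\leq C\Err(\omega).
\end{equation}
Choose a smooth $\psi\geq0$ supported in $\cB$, with $\sum_{\gamma\in\Gamma}\psi\circ\gamma=1$ and $|d\psi|$ small. The smooth $(1,0)$-form $\eta=\sum_{\gamma\in\Gamma}\chi(\gamma)^{-1}\gamma^*(\psi\omega)$ is $\chi$-equivariant. On $\cB$ we have
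\[ \eta-\omega=\sum_{\gamma\in\Sigma}(\psi\circ\gamma)\bigl(\chi(\gamma)^{-1}\gamma^*\omega-\omega\bigr). \]
Hence $\|\eta-\omega\|_\cB$ and $\|\overline\partial\eta\|_\cB$ are at most a small multiple of $\Err(\omega)$.

On $Y$, write $\eta=\omega_0+\partial\varphi$ with $\omega_0$ holomorphic. Then $\omega_0\in\Omega_\chi$ and $\|\partial\varphi\|^2\ll\|\overline\partial\eta\|^2/\lambda_1(Y)$. The surface $Y$ has small area and systole $\gg1$, so its Cheeger constant is $\gg1/\operatorname{area}(Y)$. By Cheeger's inequality $1/\lambda_1(Y)$ is small. This proves \eqref{eq:stable}.

Now consider the hermitian form $\Err^2$ on polynomial differentials with $N$ terms, relative to $\|\cdot\|_\cB^2$. By \eqref{eq:tail}, at least $\dim\Omega_\chi$ of its eigenvalues are at most $C^{O(1)}e^{-2N/C}$. By \eqref{eq:stable}, applied to polynomials orthogonal to $\Omega_\chi$, all the others are at least $C^{-2}$. By \eqref{eq:stable} again, unit vectors in the span of the eigenvectors of the first kind lie within $C^{O(1)}e^{-N/C}$ of $\Omega_\chi$.

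We compute the matrix of this form by power series expansion, and then an orthonormal basis of that span. For a sufficiently large small $N$, Cauchy's estimate converts this into the required precision on Taylor coefficients.
\end{proof}

\begin{alg}\label{alg:galois}
Given $f$, $\ell$, and $\lambda$, compute $\rbar$ as follows.
\begin{enumerate}
\item Compute $\cL$ by Proposition \ref{prop:class}, and list $\cZ_+$ and $\cZ_-$.
\item For each $x\in\cZ$, approximate the ratio $t_x/w$ and the matrices $A(x)$ and $A(x,\cL)$.
\item Recognize the entries as algebraic numbers. Compute the normal closure $L\subset\C$ over $F$ of the field they generate over $E$, and compute $\Gal(L/F)$.
\item For each $\sigma\in\Gal(L/F)$ and $x\in\cZ$, find $x'\in\cZ$ with $A(x')=\sigma A(x)$. Take $x'$ in the same half as $x$ if $\sigma$ fixes $i$, and in the other half otherwise. Read a row of $\sigma A(x,\cL)$ as a power series in $t_{x'}$, and apply Lemma \ref{lem:numeric}(b) to obtain a character on the component of $X_1$ through $\pr x'$.
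\item Assemble these characters into an element $\sigma\cL\in J$ fixed by $\wh F^\times$. Return the action of $\Gal(L/F)$ on a minimal nonzero submodule of the span of the $\sigma\cL$.
\end{enumerate}
\end{alg}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
We show that Algorithm \ref{alg:galois} is correct and runs in polynomial time.

In step 2 we use Lemma \ref{lem:numeric}(a). The coefficients of an orthonormal basis have modulus at most $\exp O(M)$. By Proposition \ref{prop:height}(a), a small number of bits therefore distinguishes zero from nonzero maximal minors. Any independent set of columns extends to a nonzero maximal minor, so its Gram determinant is bounded below in the same way. Thus we can find the pivots and the zero entries exactly, and approximate the rest.

In step 3, the entries lie in $L_0$ and have small height by Proposition \ref{prop:height}(b). Also $L\subseteq L_0$. So this step takes polynomial time.

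For step 4, let $\widetilde\sigma\in G_F$ be any lift of $\sigma$. By \eqref{eq:equiv}, the point $\widetilde\sigma x$ satisfies the conditions imposed on $x'$, so some $x'$ is found. By Lemma \ref{lem:trunc}, there is an isomorphism of components taking $x'$ to $\widetilde\sigma x$ and matching their coordinates. By Lemma \ref{lem:rigid}, it lies over the action on $X_1$ of an element of $\wh F^\times$. That action is defined over $F$ and fixes $\cL$, so it fixes $\widetilde\sigma\cL$. Therefore
\[ A(x',\widetilde\sigma\cL)=A(\widetilde\sigma x,\widetilde\sigma\cL)=\sigma A(x,\cL), \]
and the character found is that of $\widetilde\sigma\cL$ on the component through $\pr x'$.

The points $\widetilde\sigma x$ meet every component of $X$. So the points $\pr x'$ meet every $\wh F^\times$-orbit of components of $X_1$, and step 5 recovers $\widetilde\sigma\cL$. In particular $\widetilde\sigma\cL$ depends only on $\sigma$. Since $L$ is Galois over $F$, the action of $G_F$ on the span of the conjugates of $\cL$ factors through $\Gal(L/F)$, and it is given by $\sigma(\sigma'\cL)=(\sigma\sigma')\cL$. By Proposition \ref{prop:class}, this span has at most $\ell^4$ elements and its minimal nonzero submodules are isomorphic to $\rbar$.
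\end{proof}

\section{Hecke operators of large norm}\label{sec:final}

We return to arbitrary $n$, and \emph{small} again means at most $Q^{O(1)}$. The following theorem extends the zero-free half-plane for Dirichlet $L$-functions of \cite{OpenAI}; see also Liu \cite{Liu}.

\begin{theorem}[{Cureton--Thorner \cite[Theorem 1.1]{CT}}]\label{thm:CT}
There is an absolute constant $\delta>0$ such that the Dedekind zeta function of every number field is nonzero for $\Re s>1-\delta$.
\end{theorem}

We need only the following consequence, of the same kind as the effective Chebotarev theorem of Frei--Sofos--Widmer \cite{FSW}.

\begin{lemma}\label{lem:primes}
Let $K=\Q(\theta)$ be as in section \ref{sec:modl}. There is a small $C$ with the following property. For $y\geq C$, the product of the primes $\ell\leq y$ such that $\ell\equiv3\pmod4$, $\ell\nmid\Xi$, and $K$ embeds in $\Q_\ell$ is at least $e^{y/C}$.
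\end{lemma}

\begin{proof}
Fix a smooth $\phi\geq0$ supported in $[1/2,1]$ with integral $1$. Let $K'$ be $K$ or $K(i)$. The explicit formula and the standard count of zeros \cite[\S\S5.3, 5.5]{IK}, together with Theorem \ref{thm:CT}, give
\[ \sum_{\mathfrak a}\Lambda_{K'}(\mathfrak a)\,\phi(\Nm\mathfrak a/y)=y+O\bigl(y^{1-\delta}(\log|\!\disc K'|+[K':\Q])\bigr). \]
Here $\log|\!\disc K'|$ and $[K':\Q]$ are small. Ideals whose norm is not prime contribute $O([K':\Q]\sqrt y\log y)$. Ideals dividing $2\Xi$ contribute a small amount.

Subtract half of the formula for $K(i)$ from the formula for $K$. For $y$ beyond a small bound, the primes of $K$ of degree $1$ that are inert in $K(i)$ and do not divide $\Xi$ contribute at least $y/4$. These lie above primes $\ell\equiv3\pmod4$, and at most $[K:\Q]$ of them lie above each $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:newforms}, we compute representatives $f$ for the Galois orbits over $\Ft$ of the newforms in the given space, and their fields $K_f$. By multiplicity one, the Hecke module is $\prod_fK_f$, with $T_\fp$ acting as multiplication by $(a_\fp(f))_f$. Fix an $\Ft$-basis of this product before reading $\fp$. It suffices to compute each $a_\fp=a_\fp(f)$. Primes $\fp\mid6$ are covered by Corollary \ref{cor:newforms}.

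\emph{Suppose that $n$ is even.} Write $K=K_f=\Q(\theta)$ and $N=[K:\Q]$. The element
\[ \beta=\disc(\theta)(\Nm\fp)^{|k|}a_\fp \]
lies in $\Z[\theta]$. Its length in the Minkowski embedding is at most an explicit $H$ with $\log H\leq Q^{O(1)}\log\Nm\fp$.

Run through the primes $\ell\equiv3\pmod4$ with $\ell\nmid\Xi\Nm\fp$ in increasing order. Whenever the minimal polynomial of $\theta$ has a root modulo $\ell$, lift one root to an embedding $\lambda$, and compute $\rbar_{f,\lambda}$ on $\Gal(L/F)$ by Theorem \ref{thm:galois}.

Next compute the ring $\Z_L/\fp\Z_L$. This needs only an order that is maximal at the rational prime below $\fp$, and one is found in deterministic time polynomial in $Q\ell$ and $\log\Nm\fp$ \cite[\S4]{Lenstra}. Find $\sigma\in\Gal(L/F)$ such that the elements $\sigma(u)-u^{\Nm\fp}$, for $u$ in a basis of this ring over the prime field, generate a proper ideal. Then $\sigma$ is a Frobenius element at some prime above $\fp$. As $\rbar_{f,\lambda}$ is unramified at $\fp$, the trace of $\rbar_{f,\lambda}(\sigma)$ is $a_\fp$ modulo $\lambda$.

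Stop when the product $\Pi$ of the primes used satisfies $\Pi^{1/N}>2^{N+1}H$. We then know $\beta$ modulo an ideal of $\Z[\theta]$ of index $\Pi$. Every nonzero element of this ideal has norm divisible by $\Pi$, and hence length at least $\Pi^{1/N}$. So Babai's nearest plane algorithm \cite{Babai}, which approximates closest vectors within a factor $2^{N/2}$, recovers $\beta$.

By Lemma \ref{lem:primes}, all primes used satisfy $\ell\leq Q^{O(1)}\log\Nm\fp$, which gives the stated running time. If we use the prime ideal theorem for $K$ and $K(i)$ in place of Theorem \ref{thm:CT}, we get $\ell\leq C(F,k,\fN)\log\Nm\fp$ and the weaker bound stated in the introduction.

\emph{Suppose that $n$ is odd.} The three fields $F(\sqrt2)$, $F(\sqrt3)$, $F(\sqrt6)$ are totally real of degree $2n$ and have small discriminant. The product of their quadratic characters is trivial, so $\fp\nmid6$ splits in one of them, say $F'$; Euler's criterion tells us which.

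By Langlands \cite{Langlands}, $f$ has a base change $f'$ to $F'$. It is cuspidal, since a holomorphic form of weight at least $2$ is not induced from a totally real extension. It has weight $(k,k)$, trivial character, and level dividing $\fN\Z_{F'}$. Away from $6\fN$, its eigenvalue at a prime above $\fq$ is $a_\fq$ if $\fq$ splits and $a_\fq^2-2\Nm\fq$ if $\fq$ is inert.

Using Lemmas \ref{lem:hecke} and \ref{lem:sep}, we find in polynomial time an eigenvector belonging to $f'$ on the definite algebra over $F'$, with coefficients in $K_f\widetilde{F'}$. The even case, applied to $f'$ and a prime of $F'$ above $\fp$, returns $a_\fp$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Babai} L.~Babai, \emph{On Lov\'asz' lattice reduction and the nearest lattice point problem}, Combinatorica \textbf{6} (1986).

\bibitem{BP} R.~Ba\"it and A.~Page, \emph{Computing the cohomology of Shimura curves in quasi-linear time}, arXiv:2609.29209.

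\bibitem{Ber1} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{Ber2} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem{BDF} S.~Bhattacharyya, G.~De Lauri, and D.~Fretwell, \emph{Hecke modules associated to certain even ternary lattices of half-discriminant $N^2$}, arXiv:2610.16505.

\bibitem{Birch} B.~Birch, \emph{Hecke actions on classes of ternary quadratic forms}, Computational number theory (Debrecen, 1989), de Gruyter, 1991.

\bibitem{Blasius} D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem{Bost} J.-B.~Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque \textbf{237} (1996).

\bibitem{BLR} N.~Boston, H.~W.~Lenstra, and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris \textbf{312} (1991).

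\bibitem{Breuil} C.~Breuil, \emph{Une remarque sur les repr\'esentations locales $p$-adiques et les congruences entre formes modulaires de Hilbert}, Bull. Soc. Math. France \textbf{127} (1999).

\bibitem{Bruin} P.~Bruin, \emph{Modular curves, Arakelov theory, algorithmic applications}, Ph.D. thesis, Leiden, 2010.

\bibitem{Brumley} F.~Brumley, \emph{Effective multiplicity one on $\GL_n$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. \textbf{128} (2006).

\bibitem{Buser} P.~Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ec. Norm. Sup. \textbf{15} (1982).

\bibitem{Car1} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).

\bibitem{Car2} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup. \textbf{19} (1986).

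\bibitem{CT} Cureton and Thorner, \emph{A quasi-Riemann hypothesis for Dedekind zeta functions}, Axiom Math report, preprint hexagon:2610.00200v2, 2026.

\bibitem{DF} G.~De Lauri and D.~Fretwell, \emph{Hecke modules associated to certain ternary lattices of half-discriminant $p^2$ and $4p^2$}, arXiv:2610.13295.

\bibitem{DV} L.~Demb\'el\'e and J.~Voight, \emph{Explicit methods for Hilbert modular forms}, Elliptic curves, Hilbert modular forms and Galois deformations, Birkh\"auser, 2013.

\bibitem{Dimitrov} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup. \textbf{38} (2005).

\bibitem{DR} B.~Dwork and P.~Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. \textbf{256} (1979).

\bibitem{EC} B.~Edixhoven and J.-M.~Couveignes (eds.), \emph{Computational aspects of modular forms and Galois representations}, Ann. of Math. Stud. 176, Princeton, 2011.

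\bibitem{FSW} C.~Frei, E.~Sofos, and M.~Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup. \textbf{11} (1978).

\bibitem{GV} M.~Greenberg and J.~Voight, \emph{Computing systems of Hecke eigenvalues associated to Hilbert modular forms}, Math. Comp. \textbf{80} (2011).

\bibitem{HTV} J.~Hein, G.~Tornar\'ia, and J.~Voight, \emph{Computing Hilbert modular forms as orthogonal modular forms}, arXiv preprint, June 2025.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Jav} A.~Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, with an appendix by P.~Bruin, Algebra Number Theory \textbf{8} (2014).

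\bibitem{KLL} R.~Kannan, A.~K.~Lenstra, and L.~Lov\'asz, \emph{Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers}, Math. Comp. \textbf{50} (1988).

\bibitem{Kisin} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009).

\bibitem{KMSV} M.~Klug, M.~Musty, S.~Schiavone, and J.~Voight, \emph{Numerical calculation of three-point branched covers of the projective line}, LMS J. Comput. Math. \textbf{17} (2014).

\bibitem{KSW} S.~Kuga, A.~Seymour-Howell, and S.~Wakatsuki, \emph{The Eichler--Selberg trace formula for Hilbert cusp forms, the class numbers of quartic CM fields, and their distributions}, arXiv:2607.01957.

\bibitem{Landau} S.~Landau, \emph{Factoring polynomials over algebraic number fields}, SIAM J. Comput. \textbf{14} (1985).

\bibitem{Langlands} R.~Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Stud. 96, Princeton, 1980.

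\bibitem{Lenstra} H.~W.~Lenstra, \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. \textbf{26} (1992).

\bibitem{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Macbeath} A.~M.~Macbeath, \emph{Groups of homeomorphisms of a simply connected space}, Ann. of Math. \textbf{79} (1964).

\bibitem{MR} C.~Maclachlan and A.~Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Springer, 2003.

\bibitem{MS} J.~Milne and K.-y.~Shih, \emph{The action of complex conjugation on a Shimura variety}, Ann. of Math. \textbf{113} (1981).

\bibitem{OpenAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, September 2026.

\bibitem{Pila} J.~Pila, \emph{Frobenius maps of abelian varieties and finding roots of unity in finite fields}, Math. Comp. \textbf{55} (1990).

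\bibitem{Schoof} R.~Schoof, \emph{Elliptic curves over finite fields and the computation of square roots mod $p$}, Math. Comp. \textbf{44} (1985).

\bibitem{Shimura} G.~Shimura, \emph{On canonical models of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{91} (1970).

\bibitem{Taylor} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. \textbf{98} (1989).

\bibitem{Voight} J.~Voight, \emph{Identifying the matrix ring: algorithms for quaternion algebras and quadratic forms}, Quadratic and higher degree forms, Springer, 2013.

\bibitem{VW} J.~Voight and J.~Willis, \emph{Computing power series expansions of modular forms}, Computations with modular forms, Springer, 2014.

\bibitem{YZ} X.~Yuan and S.-W.~Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. \textbf{187} (2018).

\end{thebibliography}

\end{document}
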